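\documentclass{article}
\usepackage[top=2cm,bottom=2cm,left=1.8cm,right=1.8cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{op}[theorem]{Open Questions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Sr}{\mathcal{S}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\g}{\nabla}
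\newcommand{\dr}{\partial}

\title{Min-max theory for Willmore energies in every even dimension and topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop a min-max theory for scale-invariant curvature energies of immersions of closed manifolds of even dimension $n\geq 2$ into $\R^d$. For every coercive energy, topology and codimension, each nontrivial min-max value is the sum of the energies of finitely many critical immersions with isolated singularities, which fit together into the original manifold. For $n=2$, this extends to arbitrary genus the Willmore min-max theorem known for spheres. For $n\geq4$ and simply connected domains, the critical immersions are smooth. The same analysis gives energy quantization in dimension $n\geq 4$ for critical points of energies that need not be coercive, such as the Graham--Reichert functional. The main tool is a Pohozaev identity for ambient dilations, summed over all the sheets that cross a given annulus.
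\end{abstract}

\section{Introduction}

Min-max arguments turn the topology of a space of immersions into distinguished submanifolds. One fixes a homotopy class of families of immersions, minimizes over this class the maximum of a curvature energy, and looks for a critical point at the resulting level. When the energy is scale invariant, nearly optimal families can degenerate at many scales at once. The central question is then whether the critical points seen at these scales account for all of the energy. We answer it for the Willmore energy and for its analogues in all even dimensions. In what follows, $n=2m\geq2$, $d>n$, and $\Sigma$ is a closed connected $n$-manifold, orientable or not. An immersion $\Phi\in\Imm(\Sigma;\R^d)$ is smooth, with second fundamental form $A$, mean curvature $H=\frac1n\mathrm{tr}A$ and traceless part $\Ao$.

When $n=2$, the model is the Willmore energy $W=\int|H|^2$. Bernard and Rivi\`ere \cite{BR} proved energy quantization for Willmore surfaces whose conformal classes stay in a compact set. For degenerating classes, Laurain and Rivi\`ere \cite{LR} found a residue that measures the possible loss in a collar, and Martino \cite{Ma} excluded this loss in $\R^3$ under an index bound. Li, Yin and Zhou \cite{LYZ} described the collars that carry energy; see also the recent work of Li and Qi \cite{LQ}. These results concern exact solutions, whereas a min-max scheme only produces approximate ones. Rivi\`ere \cite{Ri} carried out such a scheme for $\Sigma=\s^2$ by a viscosity method, and Michelat \cite{Mi} added index bounds. The extension to positive genus is raised as a problem in the introduction of \cite{Ma}.

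When $n\geq4$, analogues of $W$ come from the renormalized volume of Graham and Witten \cite{GW}. For $n=4$, one obtains the Graham--Reichert functional \cite{GR}
\[
\Er_{GR}(\Phi)=\int_\Sigma|\g H|^2-|A\cdot H|^2+7|H|^4.
\]
Martino and Rivi\`ere \cite{MR} provided a functional framework for such energies. They constructed controlled atlases and proved weak compactness, away from finitely many points, under a bound on
\[
\Er(\Phi)=\sum_{j=0}^{m-1}\int_\Sigma|\g^jA|^{\frac n{j+1}}.
\]
They left open the topology of the limit and the behaviour between scales \cite[Open Questions 1.4]{MR}. Weak critical points are analytic, by Bernard, Lan, Martino and Rivi\`ere \cite{BLMR} for $n=4$ and by Lan \cite{Lan} in general. We know of no earlier min-max or quantization theorem in these dimensions. We work with the class of energies of \cite{Lan}.

\begin{defi}
An energy is \emph{admissible} if it has the form $\Fr(\Phi)=\int_\Sigma|\g^{m-1}A|^2+P$, where $P$ is a linear combination of complete contractions of tensors $\g^{j_1}A\otimes\dots\otimes\g^{j_l}A$ with $l\geq4$, $j_i\leq m-1$ and $\sum(j_i+1)=n$. It is \emph{coercive} if $\int_\Sigma|A|^n\leq C(1+\Fr(\Phi))$ on $\Imm(\Sigma;\R^d)$.
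\end{defi}

For $n=2$, the only admissible energy is $\int|A|^2=4W-4\pi\chi(\Sigma)$, which is coercive. For $n\geq4$, the generalized Willmore energies are admissible after normalization and integration by parts \cite[Section 1]{Lan}. Coercive examples are $\int|\g^{m-1}A|^2+|A|^n$ and, for $n=4$, the conformal invariants $\Er_{GR}+c\int|\Ao|^4$ with $c>\frac1{12}$.

We now describe the limits. Consider a finite rooted tree, with points $p_k^\beta\in\R^d$ and radii $r_k^\beta>0$ attached to each vertex $\beta$. For each child $\gamma$ of $\beta$, we require that $r_k^\gamma/r_k^\beta\to0$ and that $(p_k^\gamma-p_k^\beta)/r_k^\beta$ converges. The limits are distinct for distinct children, and they form a finite set $S^\beta$.

\begin{defi}\label{def:tree}
A sequence of closed immersions $\Phi_k$ \emph{converges to a critical bubble tree} $(\Psi^\beta)$ if, for some such data, the following properties hold.
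\begin{enumerate}
\item[(a)] Up to reparametrization, $\Phi_k^\beta=(\Phi_k-p_k^\beta)/r_k^\beta$ converges smoothly over compact subsets of $\R^d\setminus S^\beta$ to a proper immersion $\Psi^\beta\colon M^\beta\to\R^d\setminus S^\beta$, possibly disconnected, which solves the Euler--Lagrange equation of $\Fr$. For the root, the maps $\Phi_k^\beta$ are uniformly bounded.
\item[(b)] $M^\beta$ has finitely many ends. Each is the graph of a function $u$ over a punctured ball of an $n$-plane, centred at a point of $S^\beta$, or over the exterior of a ball in an $n$-plane. For some $\alpha\in(0,1)$ and all $0\leq j\leq m+1$, we have respectively
\[
|D^ju(y)|\leq C|y|^{1+\alpha-j}\qquad\text{or}\qquad|D^ju(y)|\leq C|y|^{1-\alpha-j}.
\]
The function $u$ is single-valued if $n\geq4$ and finitely valued if $n=2$.
\item[(c)] The singularities are balanced: the first variation of $\Fr$ at $\Psi^\beta$ along $X\circ\Psi^\beta$ vanishes for every $X\in C_c^\infty(\R^d;\R^d)$, including those $X$ that move the points of $S^\beta$.
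\item[(d)] For a child $\gamma$ of $\beta$, let $N_k^\gamma(\Lambda)=\{\Lambda r_k^\gamma\leq|\Phi_k-p_k^\gamma|\leq r_k^\beta/\Lambda\}$. For $\Lambda$ and then $k$ large, every component of this neck is diffeomorphic to $\s^{n-1}\times[0,1]$. Moreover,
\[
\lim_{\Lambda\to\infty}\limsup_{k\to\infty}\ \Er\big(\Phi_k;N_k^\gamma(\Lambda)\big)=0.
\]
\end{enumerate}
\end{defi}

The complement of the necks consists of truncated copies of the $M^\beta$. Thus the domain is recovered by joining the ends of the $M^\beta$ with cylinders. Since the density of $\Fr$ is bounded by a multiple of that of $\Er$, properties (a), (b) and (d) give
\begin{equation}\label{eq:identity}
\lim_{k\to\infty}\Fr(\Phi_k)=\sum_\beta\Fr(\Psi^\beta).
\end{equation}
The same identity holds for $\Er$, for $W$ if $n=2$, and for $\Er_{GR}$ if $n=4$.

Let $Z$ be a compact metric space, $Z_0\subset Z$ a closed and possibly empty subset, and $b\in\R\cup\{+\infty\}$. Let $\Gamma$ be a homotopy class, relative to $Z_0$, of continuous maps $\Upsilon\colon Z\to\{\Fr<b\}\subset\Imm(\Sigma;\R^d)$. Its \emph{width} is
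\[
\w=\inf_{\Upsilon\in\Gamma}\ \max_{z\in Z}\ \Fr(\Upsilon(z)).
\]
Our main result is the following.

\begin{theorem}\label{th:main}
Let $\Fr$ be admissible and coercive, and assume that $\w>\sup_{Z_0}\Fr\circ\Upsilon$. Then there is a sequence in $\Imm(\Sigma;\R^d)$ converging to a critical bubble tree $(\Psi^\beta)$ such that
\[
\w=\sum_\beta\Fr(\Psi^\beta).
\]
If $n\geq4$ and $H^1(\Sigma;\Z_2)=0$, every $\Psi^\beta$ extends across $S^\beta$ to a smooth complete critical immersion.
\end{theorem}

For $n=2$, every nontrivial Willmore min-max value, in any genus and codimension, is therefore a finite sum of energies of Willmore surfaces with isolated singularities. We record two consequences. The second uses that all immersions of $\s^6$ into $\R^7$ are regularly homotopic \cite{Sm}, because $\pi_6(SO(7))=0$.

\begin{corollary}\label{cor:morse}
Let $\Fr$ be admissible and coercive, and let $a<b$. If no critical bubble tree arising from $\Imm(\Sigma;\R^d)$ has total energy in $[a,b)$, then $\{\Fr<a\}\subset\{\Fr<b\}$ is a weak homotopy equivalence.
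\end{corollary}

\begin{corollary}\label{cor:eversion}
Let $\Fr=\int|\g^2A|^2+|A|^6$ and let $\iota\colon\s^6\to\R^7$ be the inclusion. The width of the paths from $\iota$ to $-\iota$ is larger than $\Fr(\iota)$. It is a finite sum of energies of smooth complete critical hypersurfaces, at least one of which is neither a plane nor a round sphere.
\end{corollary}

Our second result requires no coercivity, so it applies to $\Er_{GR}$. It answers the questions of \cite{MR} along sequences of critical points.

\begin{theorem}\label{th:quant}
Let $n\geq4$ and let $\Fr$ be admissible. Let $\Phi_k\colon\Sigma_k\to\R^d$ be critical immersions of closed connected manifolds with $\int|\Ao_k|^n\leq E$. Then a subsequence converges to a critical bubble tree, and the tangent plane oscillates by at most $C\Lambda^{-\alpha}$ on each component of $N_k^\gamma(\Lambda)$.
\end{theorem}

The proof also works for $n=2$. That case belongs to the line of work recalled above, and we do not count it among our contributions.

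The key point is to locate necks in the target rather than in the domain. In a nearly flat neck, the only mode of the linearized equation that does not decay is $\ell(y)\log|y|$, with $\ell$ linear. It describes a slow rotation of the tangent plane, and for $n=2$ it is the profile found in \cite{LYZ}. A single neck need not separate $\Sigma$, so no conservation law forces $\ell$ to vanish. However, the union of all the necks that cross a sphere of $\R^d$ bounds the part of $\Sigma$ inside this sphere. We dilate that part. Each sheet then contributes to the first variation a positive definite quadratic form in its own $\ell$, and these contributions cannot cancel.

This argument survives a viscous regularization, up to an error controlled by an entropy condition. The combination of such a condition with a Pohozaev identity is modelled on Lamm's work on approximate harmonic maps \cite{La} and on \cite{Ri}. The conservation law of dilations for $W$ is due to Bernard \cite{Be}. We obtain the entropy condition by decreasing two regularized energies at once, which replaces Struwe's monotonicity argument \cite{St}.

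Our results do not bound the Morse index of the bubbles, and they do not exclude bubbling.

\begin{op}
\begin{enumerate}
\item Can one arrange that the sum of the indices of the $\Psi^\beta$ is at most $\dim Z$?
\item Which widths are attained by a single smooth immersion of $\Sigma$?
\end{enumerate}
\end{op}

\subsubsection*{Organization of the paper.}
Section \ref{sec:setting} introduces the regularized energies and the tools that we quote. Section \ref{sec:extrinsic} contains volume and curvature estimates independent of the viscosity. Section \ref{sec:neck} proves the decay estimate in a neck. In Section \ref{sec:closure}, we build the bubble tree and prove Theorem \ref{th:quant}. In Section \ref{sec:minmax}, we construct the min-max sequence and prove Theorem \ref{th:main} and its corollaries.

\section{Geometric and analytic setting}\label{sec:setting}

\subsection{Notations}
Balls of $\R^d$ are written $B(p,r)$, and $B_r$ is a ball of $\R^n$. The normal component of a vector $X$ is $X^\perp$, and $\g$ is induced by the Levi-Civita and normal connections. We write $H^J=W^{J,2}$. An admissible energy $\Fr$ is fixed. Constants depend on $n$, $d$, $\Fr$ and the bounds appearing in each statement.

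\subsection{The regularized energies}
We set
\[
\Gr(\Phi)=\int_\Sigma|\g^mA|^2+|A|^{n+2},\qquad \Sr(\Phi)=\vol(\Phi)^{1/m}\,\Gr(\Phi).
\]
Given $\tau,\lambda\geq0$, an immersion is \emph{$(\tau,\lambda)$-critical} if it is critical for $\Fr+\tau\Gr+\lambda\vol$. If it is also closed, we define $\eta\geq0$ by
\[
\eta^2=\tau\,\Gr(\Phi)+\lambda\,\vol(\Phi).
\]
The immersion $\Phi/r$ is then $(\tau r^{-2},\lambda r^n)$-critical, with the same values of $\eta$ and $\Sr$.

\subsection{Lagrangians in coordinates}
A \emph{monomial} in a map $f$ is an expression $c(Df)[D^{a_1}f,\dots,D^{a_l}f]$, where $a_i\geq2$ and $c$ is a smooth function with values in multilinear maps. It has $l\geq0$ factors, of orders $a_i$, and its \emph{weight} is $\sum(a_i-1)$. In any chart, $\g^jA$ is a sum of monomials in $\Phi$ of weight $j+1$.

For a graph $\Phi(y)=(y,u(y))$, the only one of these monomials with a single factor is $(0,D^{j+2}u)^\perp$. By induction, $D^{j+2}u$ is in turn a polynomial of weight $j+1$ in $A,\dots,\g^jA$, with coefficients smooth in $Du$; here $\g^iA$ has weight $i+1$. We use this freely to transfer bounds. We also recall that if $|A|\leq1/s$ on an intrinsic ball of radius $s$, then a neighbourhood of its centre is a graph of slope at most $1$ over a ball of radius $cs$ in the tangent plane.

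For a graph, the densities of $\Fr$ and $\Gr$ are
\begin{equation}\label{eq:densities}
F(u)=B(Du)[D^{m+1}u,D^{m+1}u]+F'(u),\qquad G(u)=\tilde B(Du)[D^{m+2}u,D^{m+2}u]+G'(u).
\end{equation}
The forms $B$ and $\tilde B$ are positive definite, and $B(0)$ is the Euclidean scalar product. The term $F'$ (resp.\ $G'$) is a sum of monomials of weight $n$ (resp.\ $n+2$) with at least three factors. Their orders are at most $m+1$ (resp.\ $m+2$), and at most one factor reaches that order. For a Lagrangian $L$, we write $L_a=\dr L/\dr(D^au)$, so that the first variation along $\varphi$ is $\sum_a\int L_a\cdot D^a\varphi$.

Products are estimated by H\"older's inequality and the Sobolev embeddings on a ball: if $(J-1)p>n$, then
\begin{equation}\label{eq:sobolev}
\|D^af\|_{L^{p(J-1)/(a-1)}}\leq C\|f\|_{W^{J,p}}\qquad(1\leq a\leq J),
\end{equation}
and the embedding is compact for $a<J$. The next lemma is proved with Angenent's parameter trick \cite{An}.

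\begin{lemma}\label{lm:smooth}
Let $J\geq2$, $2\leq p<\infty$ and $(J-1)p>n$. Let $L(u)=B_0(Du)[D^Ju,D^Ju]+L'(u)$, with $B_0$ smooth and positive definite. Assume that $L'$ is a sum of monomials of weight at most $2J-2$, with factors of order at most $J$ and at most one factor of order $J$. Then every weak solution $u\in W^{J,p}$ of the Euler--Lagrange system of $L$ is smooth.
\end{lemma}

\begin{proof}
By \eqref{eq:sobolev}, the map $u\mapsto L_a(u)$ is smooth from $W^{J,p}$ to $L^{q_a}$, where $\frac1{q_a}=\frac1p+\frac{J-a}{p(J-1)}\leq1$. The map $\varphi\mapsto D^a\varphi$ is bounded from $W^{J,p'}$ to $L^{q_a'}$, and it is compact for $a<J$. Hence the Euler--Lagrange operator is smooth from $W^{J,p}$ to $W^{-J,p}$. Its differential at $u$ is $w\mapsto2(-1)^JD^J\cdot(B_0(Du)D^Jw)$ plus a compact operator.

Fix a point, say $0$. With its coefficients frozen at $0$, the principal part is an isomorphism $W_0^{J,p}(B_\rho)\to W^{-J,p}(B_\rho)$, by the $L^p$ theory of strongly elliptic systems \cite{DK}. For the homogeneous norms, its inverse is bounded independently of $\rho$. The remaining terms have small norm when $\rho$ is small. Indeed, $Du$ is continuous, and unit vectors supported in shrinking balls tend weakly to zero. We fix $\rho$ so that the differential is invertible.

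Take $\zeta\in C_c^\infty(B_\rho)$ with $\zeta(0)=1$, and set $u_z(y)=u(y+\zeta(y)z)$ for small $z\in\R^n$. The map $z\mapsto u_z\in u+W^{J,p}_0(B_\rho)$ is continuous. By a change of variables, $u_z$ solves the Euler--Lagrange system of a Lagrangian of the same type, whose coefficients are smooth in $(y,z)$. By the implicit function theorem, $z\mapsto u_z$ is smooth. In particular, $z\mapsto u_z(0)=u(z)$ is smooth.
\end{proof}

\subsection{Convergence of immersions}
We use the following results of Langer \cite{Lg} and Breuning \cite{Br}.

\begin{theorem}\label{th:LB}
\begin{enumerate}
\item[(i)] Let $p>n$. There is $r>0$, depending only on a bound for $\|A\|_{L^p}$, such that every point of a closed immersion has a neighbourhood which is a graph of slope at most $1$ over the ball of radius $2r$ in its tangent plane. A sequence of closed connected immersions with bounded $\|A\|_{L^p}$ and bounded volume subconverges in $C^1$, after translations and reparametrizations, to an immersion.
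\item[(ii)] Let $\Omega\subset\R^d$ be open. A sequence of proper immersions into $\Omega$, whose volumes and tensors $\g^jA$, $j\geq0$, are bounded over compact subsets of $\Omega$, subconverges smoothly over compact subsets, after reparametrizations, to a proper immersion.
\end{enumerate}
\end{theorem}

For closed connected immersions, we also use Topping's inequality \cite{To}
\begin{equation}\label{eq:topping}
\mathrm{diam}\,\Phi(\Sigma)\leq C\int_\Sigma|H|^{n-1},
\end{equation}
and the following inequality, obtained by iterating \cite[Theorem 12.1]{Ha}. For $0<j<J$,
\begin{equation}\label{eq:hamilton}
\|\g^jA\|_{L^{(2J+2)/(j+1)}}\leq C\,\|A\|_{L^{2J+2}}^{1-j/J}\,\|\g^JA\|_{L^2}^{j/J}.
\end{equation}
The constants do not depend on the immersion.

\section{Extrinsic estimates}\label{sec:extrinsic}

In this section, we bound the volume of extrinsic balls, prove an $\varepsilon$-regularity estimate uniform in $\tau$, and describe nearly flat annuli. We use the quantities
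\[
Q=\sum_{j=0}^{n+2}|\g^jA|^{\frac1{j+1}},\qquad
\kappa_p=\frac{|(\Phi-p)^\perp|}{|\Phi-p|}+\sum_{j=0}^{n+2}|\Phi-p|^{j+1}|\g^jA|,\qquad\kappa=\kappa_0.
\]

\subsection{Volume growth of extrinsic balls}
Under a bound on $\Er$, volume growth is established in \cite[Section 3]{MR}. To use only the $L^n$ norm, we count critical points as Chern and Lashof do \cite{CL}; see also \cite{SX}.

\begin{lemma}\label{lm:volume}
Let $\Phi\in\Imm(\Sigma;\R^d)$. With $V=C(1+\int|\Ao|^n)$, we have for all $p\in\R^d$ and $s>0$
\[
c\leq\int_\Sigma|A|^n\leq V,\qquad\vol\big(\Phi^{-1}B(p,s)\big)\leq Vs^n,\qquad\int_\Sigma\frac{|(\Phi-p)^\perp|^n}{|\Phi-p|^{2n}}\leq V.
\]
\end{lemma}

\begin{proof}
For almost every $\xi\in\s^{d-1}$, the function $\xi\cdot\Phi$ is Morse. Let $c_j(\xi)$ be its number of critical points of index $j$. By the area formula, $\int c_j\,d\xi$ is the integral of $|\det(\xi\cdot A)|$ over the part of the unit normal bundle where $\xi\cdot A$ has index $j$. Since $c_0\geq1$, we get $\int|A|^n\geq c$.

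Where the index is $1$, the form $\xi\cdot A$ has eigenvalues of both signs, so $|\xi\cdot A|\leq C|\Ao|$. The Morse inequality $c_0\leq1+c_1$ then gives $\int c_0\leq C(1+\int|\Ao|^n)$. At a point where $|\Ao|\leq|H|/4$, we have $\xi\cdot A\geq\frac14|H|\,g$ for every unit normal $\xi$ with $\xi\cdot H\geq|H|/2$. Hence $\int|H|^n\leq C\int c_0+C\int|\Ao|^n$, which proves the first estimate.

We apply this estimate to $Y/|Y|^2$, where $Y=(\Phi-p,s)\colon\Sigma\to\R^{d+1}$. The inversion preserves $|\Ao|^n\,d\vol$ and turns $|H|^n\,d\vol$ into $\big|H+2Y^\perp/|Y|^2\big|^n\,d\vol$. Therefore
\[
\int_\Sigma\frac{\big(s^2+|(\Phi-p)^\perp|^2\big)^{n/2}}{\big(s^2+|\Phi-p|^2\big)^n}\leq C\Big(1+\int_\Sigma|\Ao|^n\Big).
\]
Restricting to $\{|\Phi-p|<s\}$ gives the second estimate, and letting $s\to0$ gives the third.
\end{proof}

\subsection{Curvature estimates independent of the viscosity}

\begin{lemma}\label{lm:interior}
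Let $N\geq n+4$ and $K,\rho>0$. Assume that the graph of $u\in C^\infty(B_{2\rho})$ is $(\tau,\lambda)$-critical, with $\lambda\leq K$ and $\|u\|_{C^N(B_{2\rho})}\leq K$. Then
\[
\|u\|_{C^{N+1}(B_\rho)}\leq C\|u\|_{H^{m+2}(B_{2\rho})},
\]
where $C$ does not depend on $\tau$.
\end{lemma}

\begin{proof}
Set $\mu=\tau/(1+\tau)$ and include the volume term in $F_1$. The equation is
\[
(1-\mu)\sum_{a=1}^{m+1}\int F_a\cdot D^a\varphi+\mu\sum_{a=1}^{m+2}\int G_a\cdot D^a\varphi=0.
\]
Let $1\leq l\leq N+1$ and let $\dr$ be a partial derivative of order $l$. The terms $\dr F_a$ and $\dr G_a$ are sums of monomials with at least one factor and weight at most $n+2+l<2N$. So at most one factor has order larger than $N$, and each monomial is bounded by a constant times its factor of highest order. With $U_j=\sum_{i\leq j}|D^iu|$, we deduce from \eqref{eq:densities} that
\[
|\dr F_a|\leq CU_{m+1+l},\qquad|\dr F_{m+1}-2B(Du)D^{m+1}\dr u|\leq CU_{m+l}.
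\]
The same bounds hold for $G$, with $\tilde B$ and $m+1$ in place of $B$ and $m$.

We test with $\varphi=\dr(\zeta^2\dr u)$, where $\zeta$ is a cut-off function with $|D^j(\zeta^2)|\leq C\zeta$ for $j\leq m+2$. We move $\dr$ onto $F_a$ and $G_a$, sum over all $\dr$ of order $l$, and apply Young's inequality. This gives
\[
\int\zeta^2\big((1-\mu)|D^{m+1+l}u|^2+\mu|D^{m+2+l}u|^2\big)\leq C\int_{\mathrm{supp}\,\zeta}U_{m+l}^2+\mu\,U_{m+1+l}^2.
\]
Thus $X_l=\|u\|_{H^{m+1+l}}^2+\mu\|u\|_{H^{m+2+l}}^2$ on a ball is bounded by $CX_{l-1}$ on a slightly larger ball. We iterate up to $l=N+1$ and use $H^{m+N+2}\subset C^{N+1}$.
\end{proof}

\begin{proposition}\label{pr:eps}
For every $\delta>0$, there is $\varepsilon>0$ with the following property. If $\Phi$ is closed and $(\tau,\lambda)$-critical, $\lambda r^n\leq1$ and $\int_{\Phi^{-1}B(p,2r)}|A|^n\leq\varepsilon$, then $rQ\leq\delta$ on $\Phi^{-1}B(p,r)$.
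\end{proposition}

\begin{proof}
Otherwise, there are counterexamples $\Phi_k$ with $p=0$, $r=1$ and $\varepsilon_k\to0$. Let $x_k$ maximize $(2-|\Phi_k|)Q_k$. The maximum exceeds $\delta$, so $Q_k(x_k)>\delta/2$. On the intrinsic ball of radius $\delta/(2Q_k(x_k))$ about $x_k$, we have $|\Phi_k|<2$ and $Q_k\leq2Q_k(x_k)$.

We dilate so that $Q_k(x_k)=1$. The new parameters satisfy $\lambda_k\leq(2/\delta)^n$. Near $x_k$, the immersion is the graph of a function $u_k$ over a ball of fixed radius, with $u_k(0)=0$ and $Du_k(0)=0$. The $u_k$ are bounded in $C^{n+4}$ and $\|D^2u_k\|_{L^n}\to0$, so $u_k\to0$ in $C^{n+3}$. By Lemma \ref{lm:interior}, $u_k\to0$ in $C^{n+4}$ near $0$. This contradicts $Q_k(x_k)=1$.
\end{proof}

\subsection{Nearly flat annuli}

\begin{lemma}\label{lm:sheets}
Let $0<16s_1\leq s_2$. Let $\Phi$ be an immersion which is proper over $\{s_1/4\leq|x|\leq4s_2\}$, with $\kappa\leq\frac12$ there and $\vol(\Phi^{-1}B(0,s))\leq Vs^n$ for all $s$. Let $\omega$ be the sum of the suprema of $\kappa$ over the dyadic shells that meet $\{s_1/2\leq|x|\leq2s_2\}$.
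\begin{enumerate}
\item[(i)] The set $\{s_1\leq|\Phi|\leq s_2\}$ has at most $C$ components. Each component $U$ is the product of an interval and a slice $U\cap\{|\Phi|=s\}$. The tangent plane oscillates by at most $C\omega$ on $U$.
\item[(ii)] Suppose that $\omega$ is small and that the linear $n$-plane $P$ is within $C\omega$ of the tangent planes of $U$. Then the slices of $U$ are spheres. The part of $U$ above $\{y\in P:2s_1<|y|<s_2/2\}$ is the graph of a function $u$ defined on the connected $\theta$-fold cover of this annulus, and $|u|/|y|+|Du|\leq C\omega$. We have $\theta\leq\Theta$ for some $\Theta=\Theta(n,V)\geq1$, and $\theta=1$ if $n\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The gradient of $|\Phi|$ has length at least $\frac12$, and its flow gives the product structure. An intrinsic ball of radius $s/16$ centred on $\{|\Phi|=s\}$ has volume at least $cs^n$. Hence an $s/8$-separated subset of this level set has at most $C$ points. This bounds the number of components. It also shows that any two points of a connected slice are joined by a path of length at most $Cs$ in $\{s/2\leq|\Phi|\leq2s\}$. Integrating $A$ along these paths and along flow lines gives (i).

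In (ii), we have $|\pi_{P^\perp}\Phi|\leq|\Phi^\perp|+C\omega|\Phi|\leq C\omega|\Phi|$ on $U$. The map $\pi_P\circ\Phi$ is a local diffeomorphism. Its norm is within a factor $1+C\omega$ of $|\Phi|$ and increases along flow lines. It therefore restricts to a proper local diffeomorphism from a connected set onto the annulus, that is, to a finite covering. The volume bound controls its degree. As in \cite[Section 4.3]{MR}, the degree is $1$ for $n\geq4$ because the annulus is simply connected. The slices are diffeomorphic, through the flow, to the induced cover of $\s^{n-1}$.
\end{proof}

\section{Decay in one neck}\label{sec:neck}

In this section, we prove that the curvature decays from both ends of a nearly flat annulus, up to an error of size $\eta$. Given $E>0$, let $V$ and $\Theta$ be given by Lemmas \ref{lm:volume} and \ref{lm:sheets} for immersions with $\int|A|^n\leq E$. We set $\alpha=1/(2\Theta)$.

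\begin{theorem}\label{th:neck}
There are $\delta_0,C>0$, depending on $E$, with the following property. Let $\Phi$ be a closed connected $(\tau,\lambda)$-critical immersion with $\int|A|^n\leq E$. If $\kappa\leq\delta_0$ on $\{r\leq|\Phi|\leq R\}$, then on this set
\[
\kappa\leq C\left(\Big(\frac r{|\Phi|}\Big)^\alpha+\Big(\frac{|\Phi|}R\Big)^\alpha+\eta\right).
\]
\end{theorem}

\subsubsection*{Ideas of the proof.}
We linearize at a scale where the estimate fails. This produces one polyharmonic function for each sheet, with almost linear growth. Separation of variables leaves only the logarithmic mode. The Pohozaev identity then removes it on all the sheets at once.

\subsubsection*{Setting and notations.}
Suppose that the theorem is false. There are then $\Phi_k$ and $r_k\leq R_k$ such that, on $U_k=\{r_k\leq|\Phi_k|\leq R_k\}$,
\[
\kappa_k\leq\frac1k,\qquad\max_{U_k}\frac{\kappa_k}{w_k(|\Phi_k|)}\geq k,\qquad\text{where }w_k(\rho)=(r_k/\rho)^\alpha+(\rho/R_k)^\alpha+\eta_k.
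\]
We dilate so that the maximum is attained at a point $x_k$ with $|\Phi_k(x_k)|=1$, and we set $a_k=\kappa_k(x_k)$. Then $kw_k(1)\leq a_k\leq1/k$. Consequently, $a_k\to0$, $r_k\to0$, $R_k\to\infty$, and
\begin{equation}\label{eq:blowup}
\eta_k=o(a_k),\qquad\kappa_k\leq a_k\max\big(|\Phi_k|^\alpha,|\Phi_k|^{-\alpha}\big)\quad\text{on }U_k.
\end{equation}
The volume of $\Phi_k$ is bounded below, as one sees near $x_k$, so $\lambda_k\leq C\eta_k^2$. After extraction, either $\tau_k\to0$ or $\tau_k\geq c>0$.

\subsection{The linearized limit}
In each component $U_k^i$ of $U_k$, we choose a point with $|\Phi_k|=1$ and identify its tangent plane with $\R^n$ by a rotation of $\R^d$. We apply Lemma \ref{lm:sheets} on larger and larger annuli. After extraction, the number of components is constant, and $U_k^i$ is the graph of a function $a_kv_k^i$ over larger and larger annuli of the $\theta_i$-fold cover of $\R^n\setminus\{0\}$.

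By \eqref{eq:blowup}, the $v_k^i$ are locally bounded in $C^{n+4}$. By Lemma \ref{lm:interior}, they are locally bounded in $C^{n+5}$, so they subconverge in $C^{n+4}_{\mathrm{loc}}$ to functions $v^i$. For a graph, $(y,u)^\perp=(0,u-y\cdot Du)^\perp$. Hence $\kappa_k/a_k$ converges locally uniformly, on the $i$-th sheet, to
\begin{equation}\label{eq:kappav}
\frac{|v^i-y\cdot Dv^i|}{|y|}+\sum_{j=0}^{n+2}|y|^{j+1}|D^{j+2}v^i|\leq\max\big(|y|^\alpha,|y|^{-\alpha}\big).
\end{equation}
The left-hand side equals $1$ at some point, for some $i$. Thus at least one $v^i$ is not linear.

\begin{claim}\label{cl:modes}
We have $v^i(y)=\ell_0^i(y)+\ell^i(y)\log|y|$ for some linear maps $\ell_0^i$ and $\ell^i$. Moreover, $\tau_k\to0$.
\end{claim}

\begin{proof}
If $\tau_k\to0$, we divide the equation by $a_k$ and pass to the limit using \eqref{eq:densities}. This gives $\Delta^{m+1}v^i=0$. If $\tau_k\geq c$, then $\int|\g^mA_k|^2\leq\eta_k^2/c=o(a_k^2)$, so $D^{m+2}v^i=0$ and again $\Delta^{m+1}v^i=0$. Integrating the first term of \eqref{eq:kappav} along rays gives
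\begin{equation}\label{eq:growth}
|v^i(y)|\leq C\max\big(|y|^{1+\alpha},|y|^{1-\alpha}\big).
\end{equation}

Let $Y$ be an eigenfunction of the $\theta_i$-fold cover of $\s^{n-1}$, with eigenvalue $\nu(\nu+n-2)$, where $\nu\geq0$ lies in $\theta_i^{-1}\Z$. We have $\Delta(|y|^sY)=(s-\nu)(s+\nu+n-2)|y|^{s-2}Y$. The coefficient of $v^i$ along $Y$ therefore solves an Euler equation with indicial roots
\[
\nu+2j\qquad\text{and}\qquad2-\nu-2j,\qquad0\leq j\leq m.
\]
By \eqref{eq:growth}, only roots in $[1-\alpha,1+\alpha]$ contribute. All roots lie in $\theta_i^{-1}\Z$ and $\alpha<1/\theta_i$, so the only possibility is $1$. This is a root only for $\nu=1$, and it is then double. The corresponding eigenfunctions are the restrictions of linear functions, which proves the formula.

If $\tau_k\geq c$, the identity $D^{m+2}v^i=0$ forces $\ell^i=0$ for every $i$. This is impossible, since some $v^i$ is not linear.
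\end{proof}

\subsection{The Pohozaev identity}

\begin{claim}\label{cl:pohozaev}
We have $\displaystyle\sum_i\int_{|y|=1}\big|D^{m+1}\big(\ell^i(y)\log|y|\big)\big|^2=0$, each integral being taken on the corresponding cover.
\end{claim}

\begin{proof}
Let $\chi\in C^\infty(\R)$ equal $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For small $s$, consider the diffeomorphisms
\[
\psi_s(x)=e^{s\chi(\log|x|)}x
\]
of $\R^d$. The derivative of $(\Fr+\tau_k\Gr+\lambda_k\vol)(\psi_s\circ\Phi_k)$ at $s=0$ vanishes.

\textit{Step 1: Reduction to the sheets.}
Let $\Omega=\{e^{-1}<|y|<e^2\}$ in the cover. Outside the graphs over $\Omega$, the map $\psi_s$ is locally the identity or the dilation by $e^s$. There, the density of $\Fr$ is unchanged, and that of $\Gr$ is multiplied by $1$ or $e^{-2s}$. The contribution of this region to the variation of $\tau_k\Gr$ is thus $O(\eta_k^2)$. The whole variation of $\lambda_k\vol$ is also $O(\eta_k^2)$.

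Let $I(s,a,v)$ be the $\Fr$-energy of the map $y\mapsto\psi_s(y,av(y))$ on $\Omega$. It is a smooth function of $(s,a,v)\in\R^2\times C^{m+2}(\overline\Omega)$ near $s=a=0$. For $a=0$ the map is planar, and the density is at least quadratic in $A$ and its derivatives. Hence $I=\dr_aI=0$ at $a=0$. Up to $O(a^2)$, the map parametrizes the graph of $av_s$, where
\[
v_s(\psi_s(y))=e^{s\chi(\log|y|)}v(y).
\]
Taylor's formula in $a$ gives, uniformly for bounded $v$,
\[
\dr_sI(0,a,v)=a^2\Pi(v)+O(a^3),\qquad\Pi(v)=\frac d{ds}\Big|_{s=0}\int_{\psi_s(\Omega)}|D^{m+1}v_s|^2,
\]
and $\Pi$ is continuous on $C^{m+2}(\overline\Omega)$. In the same way, the graphs contribute $O(\tau_ka_k^2)$ to the variation of $\tau_k\Gr$. Since $\tau_k\to0$ and $\eta_k=o(a_k)$, dividing by $a_k^2$ yields
\[
\sum_i\Pi(v^i)=0.
\]

\textit{Step 2: Computation of $\Pi$.}
For $v=\ell_0+\ell\log|y|$, we have $v_s(y)=\ell_0(y)+\ell(y)f_s(\log|y|)$, where $f_s$ is the inverse of $t\mapsto t+s\chi(t)$. Thus $f_0(t)=t$ and $\dr_sf_s|_{s=0}=-\chi$. Since $D^{m+1}$ kills linear maps,
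\[
D^{m+1}v_s=|y|^{-m}\sum_{j=1}^{m+1}T_j(y/|y|)\,f_s^{(j)}(\log|y|)
\]
for some tensors $T_j$ independent of $s$. Let $q_{jl}=\int_{|y|=1}T_j\cdot T_l$. Using $n=2m$, we obtain
\[
\int_{\psi_s(\Omega)}|D^{m+1}v_s|^2=\int_{-1+s}^2\ \sum_{j,l\geq1}q_{jl}\,f_s^{(j)}f_s^{(l)}\,dt.
\]
Differentiating at $s=0$ gives
\[
\Pi(v)=-q_{11}-2\sum_{j\geq1}q_{1j}\int_{-1}^2\chi^{(j)}\,dt=-q_{11}+2q_{11}=q_{11}.
\]
Finally, $q_{11}=\int_{|y|=1}|D^{m+1}(\ell\log|y|)|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:neck}]
By Claim \ref{cl:pohozaev} and homogeneity, each $\ell^i(y)\log|y|$ is a polynomial. Hence $\ell^i=0$ and every $v^i$ is linear, a contradiction.
\end{proof}

\section{Closure of the set of regularized critical points}\label{sec:closure}

In this section, we prove the compactness theorem from which both main results follow.

\begin{theorem}\label{th:closure}
Let $\Phi_k\colon\Sigma_k\to\R^d$ be closed connected $(\tau_k,\lambda_k)$-critical immersions such that
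\begin{equation}\label{eq:entropy}
\int_{\Sigma_k}|A_k|^n\leq E,\qquad\eta_k^2\log\big(2+\Sr(\Phi_k)\big)\to0.
\end{equation}
Then a subsequence converges to a critical bubble tree. If $n\geq4$ and $H^1(\Sigma_k;\Z_2)=0$ for all $k$, every $\Psi^\beta$ extends across $S^\beta$ to a smooth complete critical immersion.
\end{theorem}

We normalize $\vol(\Phi_k)=1$. Then $\lambda_k\leq\eta_k^2\to0$, and the diameters are bounded by \eqref{eq:topping}. For large $k$, Proposition \ref{pr:eps} therefore applies at all the radii that occur below. We take $\delta_0$ as in Theorem \ref{th:neck}, and small enough for Lemma \ref{lm:sheets}(ii) to apply on annuli with $s_2=16s_1$.

\subsection{Centres and scales}

\begin{claim}\label{cl:centres}
There are points $p_k^i\in\Phi_k(\Sigma_k)$ and radii $\rho_k^i$, bounded in number, such that
\begin{equation}\label{eq:centres}
Q_k\leq\max_i\frac{10}{\rho_k^i+|\Phi_k-p_k^i|},\qquad c\,\Sr(\Phi_k)^{-1/2}\leq\rho_k^i\leq C.
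\end{equation}
\end{claim}

\begin{proof}
We drop the index $k$. Let $\varepsilon$ be given by Proposition \ref{pr:eps} for $\delta=1$, and smaller than the lower bound in Lemma \ref{lm:volume}. For $p\in\Phi(\Sigma)$, let $\rho(p)$ be the largest radius such that $\int_{\Phi^{-1}B(p,\rho(p))}|A|^n\leq\varepsilon$. It is at most the diameter, and $Q\leq2/\rho(p)$ on $\Phi^{-1}(p)$. The closed ball $\overline B(p,\rho(p))$ carries at least $\varepsilon$. By H\"older's inequality and the volume bound, $\rho(p)^2\,\Gr(\Phi)\geq c$.

We choose points $p^i$ one after the other. At each step, we consider the points whose closed ball is disjoint from those already chosen, and we pick one for which $\rho$ is at most twice its infimum over these points. The process stops after at most $E/\varepsilon$ steps. Given $p$, let $i$ be the first index whose ball meets that of $p$. Then $\rho^i=\rho(p^i)\leq2\rho(p)$ and $|p-p^i|\leq3\rho(p)$. Hence $\rho^i+|p-p^i|\leq5\rho(p)$.
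\end{proof}

Given $p\in\Phi_k(\Sigma_k)$, we say that $l\in\Z$ is \emph{bad} for $p$ if $\kappa_p>\delta_0$ somewhere in $\{e^l\leq|\Phi_k-p|\leq e^{l+1}\}$.

\begin{claim}\label{cl:bad}
The number of bad integers is bounded independently of $k$ and $p$.
\end{claim}

\begin{proof}
We take $p=0$. Suppose that the integral of $|A|^n+|\Phi^\perp|^n|\Phi|^{-2n}$ over $\{e^{l-1}\leq|\Phi|\leq e^{l+2}\}$ is at most $\varepsilon_1$. If $\varepsilon_1$ is small, Proposition \ref{pr:eps} bounds the curvature terms of $\kappa$ by $\delta_0/2$ on $\{e^{l-1/2}\leq|\Phi|\leq e^{l+3/2}\}$. There, $|\g\Phi^\perp|\leq|A||\Phi|\leq1$.

If $|\Phi^\perp|>\delta_0|\Phi|/2$ at a point of $\{e^l\leq|\Phi|\leq e^{l+1}\}$, then $|\Phi^\perp|\geq c\delta_0e^l$ on an intrinsic ball of volume at least $c(\delta_0e^l)^n$. This is impossible for small $\varepsilon_1$, so $l$ is not bad. We conclude with Lemma \ref{lm:volume}.
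\end{proof}

\subsection{Convergence of the bubbles and of the necks}
The \emph{marked scales} of the centre $p_k^i$ are $\rho_k^i$ and the numbers $e^l\geq\rho_k^i$ with $l$ bad for $p_k^i$, listed in increasing order. After extraction, we have a fixed finite list of sequences of centres and of marked scales. We may assume that the ratios of all these scales, and of the scale $1$, converge in $[0,\infty]$. We may also assume that the differences of centres, divided by any of these scales, converge in $\R^d\cup\{\infty\}$.

The root of the tree is $(p_k^1,1)$. Given a vertex $\beta$, let $S^\beta$ be the set of finite limits of $(p_k^i-p_k^\beta)/r_k^\beta$, over the indices $i$ with $\rho_k^i=o(r_k^\beta)$. For each $q\in S^\beta$, we choose one such index $i$ with limit $q$. We define a child $\gamma$ by setting $p_k^\gamma=p_k^i$ and taking for $r_k^\gamma$ the largest marked scale of $p_k^i$ that is $o(r_k^\beta)$. The scales come from a finite list and decrease strictly along each branch, so the tree is finite.

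\begin{proof}[Proof of (a)]
By \eqref{eq:centres}, the quantity $Q$ of $\Phi_k^\beta$ is bounded over compact subsets of $\R^d\setminus S^\beta$. Iterating Lemma \ref{lm:interior} bounds all derivatives of $A$ there. Lemma \ref{lm:volume} and Theorem \ref{th:LB}(ii) give a smooth limit $\Psi^\beta$.

The parameters of $\Phi_k^\beta$ are $\tau_k^\beta=\tau_k(r_k^\beta)^{-2}$ and $\lambda_k^\beta=\lambda_k(r_k^\beta)^n\to0$. If $\tau_k^\beta\to0$, the equation passes to the limit. Otherwise, after extraction, $\Gr(\Phi_k^\beta)\leq\eta_k^2/\tau_k^\beta\to0$. Then $\Psi^\beta$ is totally geodesic, and the first variation of the density of $\Fr$ vanishes pointwise along every field.
\end{proof}

\begin{proof}[Proof of (d)]
Let $\gamma$ be a child of $\beta$. Each marked scale of $p_k^\gamma$ is either at most $r_k^\gamma$ or at least $cr_k^\beta$. Hence $\kappa_{p_k^\gamma}\leq\delta_0$ on $N_k^\gamma(\Lambda_0)$ for some fixed $\Lambda_0$. By Lemma \ref{lm:sheets}, the components of $N_k^\gamma(\Lambda)$ are cylinders over spheres for $\Lambda\geq4\Lambda_0$. Writing $\varrho=|\Phi_k-p_k^\gamma|$, Theorem \ref{th:neck} gives
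\begin{equation}\label{eq:neck}
\kappa_{p_k^\gamma}\leq C\Big(\big(r_k^\gamma/\varrho\big)^\alpha+\big(\varrho/r_k^\beta\big)^\alpha+\eta_k\Big)\qquad\text{on }N_k^\gamma(\Lambda_0).
\end{equation}
Since $n/(j+1)\geq2$ for $j\leq m-1$, the density of $\Er$ is at most $C\varrho^{-n}\kappa_{p_k^\gamma}^2$ there. We sum over dyadic shells, using the volume bound and then \eqref{eq:centres}:
\[
\Er\big(\Phi_k;N_k^\gamma(\Lambda)\big)\leq C\Lambda^{-2\alpha}+C\eta_k^2\log\frac{r_k^\beta}{r_k^\gamma}\leq C\Lambda^{-2\alpha}+C\eta_k^2\log\big(2+\Sr(\Phi_k)\big).
\]
The last term tends to zero by \eqref{eq:entropy}.
\end{proof}

\subsection{Analysis of the singularities}

\begin{proof}[Proof of (b)]
We let $k\to\infty$ in \eqref{eq:neck} at each of the two scales. For $\Psi^\beta$, this gives $\kappa_q\leq C|\Psi^\beta-q|^\alpha$ near each $q\in S^\beta$, and $\kappa\leq C|\Psi^\beta|^{-\alpha}$ near infinity. These bounds are summable over dyadic shells. By Lemma \ref{lm:sheets}(i), there are finitely many ends, and the tangent planes converge along each of them at the same rate. Lemma \ref{lm:sheets}(ii), applied with the limit plane, gives the graph and the bounds for $j\leq1$. The bounds for $j\geq2$ follow from those on $\kappa$.
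\end{proof}

We write $\delta\Fr[X]$ for the integral over $M^\beta$ of the first variation of the density along a field $X\colon M^\beta\to\R^d$. All the fields considered below vanish near the ends at infinity.

\begin{claim}\label{cl:variations}
We have $\delta\Fr[X]=0$ in each of the following cases.
\begin{enumerate}
\item[(i)] On each end at a point of $S^\beta$, we have $|D^aX|\leq C|y|^{1-a}$ for $0\leq a\leq m+1$.
\item[(ii)] $X$ is the locally smooth limit of fields $X_k$ on $\Sigma_k$ which are locally constant outside the preimage, by $\Phi_k^\beta$, of a fixed compact subset of $\R^d\setminus S^\beta$.
\end{enumerate}
\end{claim}

\begin{proof}
In the first variation, the coefficient of $D^aX$ is a sum of monomials of weight $n+1-a\geq1$. By (b), it is $O(|y|^{\alpha+a-n-1})$. In case (i), the integrand is therefore $O(|y|^{\alpha-n})$. This bound persists, uniformly in $\rho$, if we cut $X$ off at $|y|=\rho$. The truncated field has compact support and so has zero first variation. We then let $\rho\to0$.

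In case (ii), the three densities of $\Fr$, $\Gr$ and $\vol$ are invariant under translations. The first variation of $\Fr+\tau_k^\beta\Gr+\lambda_k^\beta\vol$ along $X_k$ is thus an integral over a region where the convergence is smooth. It vanishes, and we pass to the limit as in the proof of (a).
\end{proof}

\begin{proof}[Proof of (c)]
Every $X\in C_c^\infty(\R^d;\R^d)$ is the sum of a compactly supported field which vanishes on $S^\beta$ and of one which is constant near each point of $S^\beta$. We apply Claim \ref{cl:variations}(i) to the first and Claim \ref{cl:variations}(ii) to the second.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:closure}]
Let $n\geq4$ and $H^1(\Sigma_k;\Z_2)=0$. Consider an end given by a graph $u$ over $B_\rho\setminus\{0\}$. Let $\zeta\in C_c^\infty(B_{\rho/2})$ equal $1$ on $B_{\rho/4}$. The graph over $\{\rho/8<|y|<3\rho/4\}$ is a smooth limit of annuli in $\Sigma_k$. Every closed connected hypersurface separates $\Sigma_k$. So the transplant of $\zeta$ to such an annulus extends, by the constants $0$ and $1$, to all of $\Sigma_k$. By Claim \ref{cl:variations}(ii), $\delta\Fr[\zeta e]=0$ for every constant vector $e$.

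Any $\varphi\in C_c^\infty(B_\rho;\R^{d-n})$ is the sum of $\zeta\varphi(0)$ and of a field covered by Claim \ref{cl:variations}(i). Hence $u$ is a weak solution on the whole of $B_\rho$. By (b), $u\in W^{m+1,p}(B_\rho)$ for some $p>2$. Lemma \ref{lm:smooth} with $J=m+1$ shows that $u$ is smooth. After filling in these points, $\Psi^\beta$ is a proper immersion into $\R^d$, hence complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:quant}]
Lemma \ref{lm:volume} bounds $\int|A_k|^n$, so Theorem \ref{th:closure} applies with $\tau_k=\lambda_k=0$. The bound on the oscillation follows from \eqref{eq:neck} with $\eta_k=0$ and Lemma \ref{lm:sheets}(i).
\end{proof}

\section{Construction of the min-max sequence}\label{sec:minmax}

In this section, we produce regularized critical points near the level $\w$ which satisfy the entropy condition.

\begin{proposition}\label{pr:minmax}
Under the assumptions of Theorem \ref{th:main}, for every small $\epsilon>0$ there is a $(\tau,\lambda)$-critical immersion $\Phi\in\Imm(\Sigma;\R^d)$ such that
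\[
|\Fr(\Phi)-\w|\leq2\epsilon,\qquad\eta^2\log\big(2+\Sr(\Phi)\big)\leq8\epsilon.
\]
\end{proposition}

\subsubsection*{Setting and notations.}
We assume that $\w+\epsilon<b$ and $\w-2\epsilon>\sup_{Z_0}\Fr\circ\Upsilon$. We set
\[
h=\log(1+\Sr),\qquad\Fr_s=\Fr+sh.
\]
These functionals are scale invariant. Choose $\Upsilon_0\in\Gamma$ with $\Fr\circ\Upsilon_0\leq\w+\epsilon/2$, and then $\sigma\in(0,\epsilon]$ with $\Fr_\sigma\circ\Upsilon_0\leq\w+\epsilon$. We work in
\[
\Rr=\big\{\Phi\in\Imm(\Sigma;\R^d):\ \Fr(\Phi)\geq\w-2\epsilon,\ \ \Fr_\sigma(\Phi)\leq\w+\epsilon\big\}.
\]
On $\Rr$, we have $\sigma h\leq3\epsilon$, so $\Sr$ is bounded. Until the end of the proof, constants may depend on $\epsilon$ and $\sigma$.

\subsection{Uniform charts}
Let $\Phi\in\Rr$ have volume $1$. Then $\Gr(\Phi)\leq C$. By \eqref{eq:hamilton} with $J=m$, the tensor $\g^jA$ is bounded in $L^{(n+2)/(j+1)}$ for $0\leq j\leq m$. Consequently, any local graph function with bounded slope is bounded in $H^{m+2}$.

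Theorem \ref{th:LB}(i) gives a fixed $r>0$ and, for each $x\in\Sigma$, a graph chart $\varphi_x\colon B_{2r}\to\Sigma$ over the tangent plane at $x$. By the volume bound, a bounded number of the sets $\varphi_x(B_r)$ cover $\Sigma$. For $X\colon\Sigma\to\R^d$, we set
\[
\|X\|_\Phi=\sup_{x\in\Sigma}\|X\circ\varphi_x\|_{H^{m+2}(B_r)}.
\]
We extend this norm to all of $\Rr$ by $\|tX\|_{t\Phi}=\|X\|_\Phi$, and we use the same notation for the dual norm. For smooth $X$, the number $\|X\|_\Phi$ is continuous in $\Phi\in\Rr$. Changes between graph charts are bi-Lipschitz and bounded in $H^{m+2}$. By the chain rule and \eqref{eq:sobolev}, they act boundedly on $H^{m+2}$.

In the charts $\varphi_x$, all our densities are sums of monomials of weight at most $n+2$, with factors of order at most $m+2$. We apply \eqref{eq:sobolev} with $J=m+2$ and $p=2$. It gives $t_0,C_0>0$ such that, for $\Phi\in\Rr$, $\|X\|_\Phi\leq1$ and $|t|\leq t_0$, the map $\Phi+tX$ is an immersion and
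\begin{equation}\label{eq:C2}
\Big|\frac{d^2}{dt^2}\Fr_s(\Phi+tX)\Big|\leq C_0\qquad\text{for all }s\in[0,\sigma].
\end{equation}

\subsection{The deformation argument}

\begin{claim}\label{cl:PS}
There are $\Phi_j\in\Rr$ and $s_j\in[\sigma/2,\sigma]$ with $\|d\Fr_{s_j}(\Phi_j)\|_{\Phi_j}\to0$.
\end{claim}

\begin{proof}
Otherwise, $\|d\Fr_s(\Phi)\|_\Phi\geq2\delta>0$ for all $\Phi\in\Rr$ and $s\in[\sigma/2,\sigma]$. Each $\Phi\in\Rr$ then admits a smooth field $X$ with
\begin{equation}\label{eq:descent}
\|X\|_\Phi<1,\qquad d\Fr_{\sigma/2}(\Phi)X<-\delta,\qquad d\Fr_\sigma(\Phi)X<-\delta.
\end{equation}
Indeed, the image of the unit ball under these two linear forms is a convex subset of $\R^2$. If it missed $(-\infty,-\delta)^2$, a separating line would give a convex combination $d\Fr_s(\Phi)$ of norm at most $\delta$.

Let $\Upsilon\in\Gamma$ satisfy $\Fr_\sigma\circ\Upsilon\leq\w+\epsilon$. The conditions \eqref{eq:descent} are open in $\Phi$ and convex in $X$. A partition of unity on the compact set $\Upsilon^{-1}(\Rr)$ gives a continuous family $X_z$ satisfying them at $\Upsilon(z)$. Let $\chi\colon\R\to[0,1]$ be continuous, equal to $0$ below $\w-2\epsilon$ and to $1$ above $\w-\epsilon$. With $t_1=\min(t_0,\delta/C_0)$, we define
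\[
\Upsilon'(z)=\Upsilon(z)+t_1\,\chi\big(\Fr(\Upsilon(z))\big)X_z,
\]
and $\Upsilon'(z)=\Upsilon(z)$ if $\Upsilon(z)\notin\Rr$. By \eqref{eq:C2}, both $\Fr_{\sigma/2}$ and $\Fr_\sigma$ decrease by at least $\frac12\delta t_1\chi(\Fr(\Upsilon(z)))$. The linear homotopy fixes $Z_0$ and stays in $\{\Fr_\sigma\leq\w+\epsilon\}\subset\{\Fr<b\}$. So $\Upsilon'\in\Gamma$, and we can iterate with the same $t_1$. Starting from $\Upsilon_0$, we obtain $\Upsilon_1,\Upsilon_2,\dots$

For each $j$, there is $z$ with $\Fr(\Upsilon_j(z))\geq\w$. For every $i\leq j$, monotonicity gives $\Fr_{\sigma/2}\geq\w$ and $\Fr_\sigma\leq\w+\epsilon$ at $\Upsilon_i(z)$. Hence
\[
\Fr=2\Fr_{\sigma/2}-\Fr_\sigma\geq\w-\epsilon\qquad\text{at }\Upsilon_i(z).
\]
Thus $\chi=1$ at every step, and $\Fr_{\sigma/2}$ has decreased by at least $j\delta t_1/2$ at the parameter $z$. This decrease is at most $\epsilon$, which is a contradiction for large $j$.
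\end{proof}

\subsection{Strong convergence}

\begin{proof}[Proof of Proposition \ref{pr:minmax}]
We normalize the immersions of Claim \ref{cl:PS} to have volume $1$. Then
\[
d\Fr_{s_j}=d\Fr+\tau_j\,d\Gr+\lambda_j\,d\vol,\qquad\tau_j=\frac{s_j}{1+\Gr(\Phi_j)},\qquad\lambda_j=\frac{\tau_j\,\Gr(\Phi_j)}m.
\]
After extraction, $\tau_j\to\tau>0$ and $\lambda_j\to\lambda$. By Theorem \ref{th:LB}(i), we may assume that $\Phi_j$ converges in $C^1$ to an immersion $\Phi$. Near any point, the $\Phi_j$ are graphs of functions $u_j$ over a fixed ball. These converge to some $u$ in $C^1$ and weakly in $H^{m+2}$.

We test with the vertical field $w_j=\zeta^2(u_j-u)$, where $\zeta$ is a cut-off function. This is allowed by density, and $\|w_j\|_{\Phi_j}$ is bounded. By \eqref{eq:sobolev}, derivatives of order less than $m+2$ converge strongly in the relevant Lebesgue spaces. Hence every term containing such a derivative of $w_j$ tends to zero. By \eqref{eq:densities}, the terms containing $D^{m+2}w_j$, except the principal one, have no other factor of order $m+2$. They also tend to zero, since $D^{m+2}w_j\rightharpoonup0$. We are left with
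\[
\int\tilde B(Du_j)[D^{m+2}u_j,D^{m+2}w_j]\to0.
\]
The same limit holds with $D^{m+2}u$ in place of $D^{m+2}u_j$, by weak convergence. Subtracting, we obtain $\int\zeta^2|D^{m+2}(u_j-u)|^2\to0$.

Thus $u_j\to u$ strongly in $H^{m+2}_{\mathrm{loc}}$, the functionals $\Fr$, $\Gr$ and $\vol$ converge, and $u$ is a weak solution of the Euler--Lagrange system of $\Fr+\tau\Gr+\lambda\vol$. By Lemma \ref{lm:smooth} with $J=m+2$ and $p=2$, the function $u$ is smooth. The graph charts make $\Phi$ a smooth $(\tau,\lambda)$-critical immersion of a manifold that is $C^1$-diffeomorphic, hence diffeomorphic, to $\Sigma$.

We have $\Phi\in\Rr$, so $|\Fr(\Phi)-\w|\leq2\epsilon$. Moreover, $\eta^2=(1+\frac1m)\tau\Gr(\Phi)\leq2\sigma$. Therefore
\[
\eta^2\log(2+\Sr)\leq2\sigma(\log2+h)\leq8\epsilon.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem and of its corollaries}

\begin{proof}[Proof of Theorem \ref{th:main}]
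We apply Proposition \ref{pr:minmax} with $\epsilon_k\to0$. The resulting immersions satisfy $\Fr(\Phi_k)\to\w$, so $\int|A_k|^n$ is bounded by coercivity. Hence \eqref{eq:entropy} holds. We conclude with Theorem \ref{th:closure} and \eqref{eq:identity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:morse}]
Consider a map $(D^j,\dr D^j)\to(\{\Fr<b\},\{\Fr<a\})$, with $j\geq0$. The width of its class in $\{\Fr<b\}$ is less than $b$. By Theorem \ref{th:main}, it cannot lie in $[a,b)$. So the map is homotopic in $\{\Fr<b\}$, relative to the boundary, to a map into $\{\Fr<a\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eversion}]
Let $\nu$ be the unit normal given by the orientation, and let $f=\max(H\cdot\nu,0)$. The Michael--Simon inequality \cite{MS}, in the form $\|f\|_{L^6}\leq C(\|\g f\|_{L^3}+\|Hf\|_{L^3})$, gives
\[
\|f\|_{L^6}\leq C_1\big(\|\g A\|_{L^3}+\|f\|_{L^6}^2\big).
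\]
Along any path from $\iota$ to $-\iota$, the quantity $\|f\|_{L^6}$ varies continuously between $0$ and $|\s^6|^{1/6}$. At a time when it equals $\min\big(\frac1{2C_1},|\s^6|^{1/6}\big)$, we get $\|\g A\|_{L^3}\geq c$. By \eqref{eq:hamilton}, it follows that $\|A\|_{L^6}\|\g^2A\|_{L^2}\geq c$. Chen's inequality $\int|H|^6\geq|\s^6|$ \cite{Ch} gives $\int|A|^6\geq\Fr(\iota)$. Hence $\Fr\geq\Fr(\iota)+c$ at that time, with $c>0$ independent of the path.

Theorem \ref{th:main} therefore applies to each homotopy class of paths, and also to their union, since the proof only uses stability under homotopies. It yields smooth complete bubbles.

Suppose that all their components are planes or round spheres. These components are the vertices of a connected graph whose edges are the components of the necks. Each edge corresponds to exactly one end at infinity, so there are as many edges as planes. By connectedness, there is at most one sphere. The total energy is then at most $\Fr(\iota)$, a contradiction.
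\end{proof}

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).
\bibitem{Be} Y. Bernard, Noether's theorem and the Willmore functional, \emph{Adv. Calc. Var.} 9 (2016).
\bibitem{BLMR} Y. Bernard, T. Lan, D. Martino and T. Rivi\`ere, The regularity of critical points to scale-invariant curvature energies in dimension 4, preprint.
\bibitem{BR} Y. Bernard and T. Rivi\`ere, Energy quantization for Willmore surfaces and applications, \em{Ann. of Math.} \em 180 (2014).
\bibitem{Br} P. Breuning, Immersions with bounded second fundamental form, \emph{J. Geom. Anal.} 25 (2015).
\bibitem{Ch} B.-Y. Chen, On the total curvature of immersed manifolds I, \emph{Amer. J. Math.} 93 (1971).
\bibitem{CL} S.-S. Chern and R. Lashof, On the total curvature of immersed manifolds, \emph{Amer. J. Math.} 79 (1957).
\bibitem{DK} H. Dong and D. Kim, On the $L_p$-solvability of higher order parabolic and elliptic systems with BMO coefficients, \emph{Arch. Ration. Mech. Anal.} 199 (2011).
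\bibitem{GR} C. R. Graham and N. Reichert, Higher-dimensional Willmore energies via minimal submanifold asymptotics, \emph{Asian J. Math.} 24 (2020).
\bibitem{GW} C. R. Graham and E. Witten, Conformal anomaly of submanifold observables in AdS/CFT correspondence, \emph{Nuclear Phys. B} 546 (1999).
\bibitem{Ha} R. Hamilton, Three-manifolds with positive Ricci curvature, \emph{J. Differential Geom.} 17 (1982).
\bibitem{La} T. Lamm, Energy identity for approximations of harmonic maps from surfaces, \emph{Trans. Amer. Math. Soc.} 362 (2010).
\bibitem{Lan} T. Lan, Regularity of critical immersions for scale-invariant curvature energies in even dimensions, arXiv:2609.39606.
\bibitem{Lg} J. Langer, A compactness theorem for surfaces with $L_p$-bounded second fundamental form, \emph{Math. Ann.} 270 (1985).
\bibitem{LR} P. Laurain and T. Rivi\`ere, Energy quantization of Willmore surfaces at the boundary of the moduli space, \emph{Duke Math. J.} 167 (2018).
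\bibitem{LQ} Y. Li and W. Qi, Three-circle inequalities for almost harmonic functions on cylinders, arXiv:2610.23648.
\bibitem{LYZ} Y. Li, H. Yin and J. Zhou, 3-circle theorem for Willmore surfaces II: degeneration of the complex structure, arXiv:2411.06453.
\bibitem{Ma} D. Martino, Energy quantization for Willmore surfaces with bounded index, arXiv:2305.08668.
\bibitem{MR} D. Martino and T. Rivi\`ere, Weak immersions with second fundamental form in a critical Sobolev space, arXiv preprint (2025).
\bibitem{MS} J. H. Michael and L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, \emph{Comm. Pure Appl. Math.} 26 (1973).
\bibitem{Mi} A. Michelat, Morse index estimates of min-max Willmore surfaces, arXiv:1808.07700.
\bibitem{Ri} T. Rivi\`ere, Willmore minmax surfaces and the cost of the sphere eversion, \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{SX} K. Shiohama and H. Xu, Rigidity and sphere theorems for submanifolds, \emph{Kyushu J. Math.} 48 (1994).
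\bibitem{Sm} S. Smale, The classification of immersions of spheres in Euclidean spaces, \emph{Ann. of Math.} 69 (1959).
\bibitem{St} M. Struwe, The existence of surfaces of constant mean curvature with free boundaries, \emph{Acta Math.} 160 (1988).
\bibitem{To} P. Topping, Relating diameter and mean curvature for submanifolds of Euclidean space, \emph{Comment. Math. Helv.} 83 (2008).
\end{thebibliography}

\end{document}
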